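\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{tikz}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\Free}{Free}
\newcommand{\from}{\colon}
\newcommand{\cantor}{2^{\omega}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\define}[1]{\emph{#1}}

\begin{document}

\title{Recursive isomorphism and Martin's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that at least one of two long-standing problems has a positive
answer: either part I of Martin's conjecture holds for all Borel functions,
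or recursive isomorphism and many-one equivalence on $2^\omega$ are universal
countable Borel equivalence relations. The proof shows that the known
obstruction to reducing an equivalence relation to recursive isomorphism
disappears off a Turing cone. We also show that recursive isomorphism on
$2^\omega$ is not uniformly universal, answering a question of Marks, and
that his conjecture on uniform universality implies both parts of Martin's
conjecture for Borel functions.
\end{abstract}

\maketitle

\section{Introduction}

This paper connects two old problems about computability and countable Borel
equivalence relations. The first is part I of Martin's conjecture. For Borel
functions, it says that a Turing invariant $F \from \cantor \to \cantor$
either has constant degree on a cone or satisfies $F(x) \geq_T x$ on a cone.
This is known for uniformly invariant and for regressive functions \cite{SS},
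and for order-preserving functions \cite{LS}. The second problem is whether
recursive isomorphism on $\cantor$ is a universal countable Borel equivalence
relation \cite{DK}. Recursive isomorphism is universal on $\omega^\omega$
\cite{DK}, on $5^\omega$ \cite{ACH}, and on $3^\omega$ \cite{M}. Marks
conjectured that it is not universal on $\cantor$, and showed that no
measure-theoretic argument can prove this
\cite[Conjecture 1.9, Theorem 1.8]{M}.

We show (Corollary~\ref{cor:main}) that \emph{either part I of Martin's
conjecture holds for every Borel function, or recursive isomorphism and
many-one equivalence on $\cantor$ are both universal}. So the conjecture that
recursive isomorphism is not universal implies all of part I for Borel
functions. Marks had observed that it implies the nonuniversality of Turing
equivalence, a consequence of Martin's conjecture which Steifer \cite{Stf}
has now proved outright. The closest earlier result is due to Day and Marks
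\cite{DM}. They derive the universality of recursive isomorphism and many-one
equivalence from a positive answer to a question of Slaman and Steel. That
question asks if Turing equivalence is \define{hyper-recursively-finite}: an
increasing union of Borel equivalence relations, in none of which a real
uniformly computes infinitely many members of its own class. We reach the
same conclusion from an arbitrary Borel counterexample to part I.

Marks also made the general conjecture that a universal countable Borel
equivalence relation is uniformly universal with respect to every way of
generating it \cite[Conjecture 1.4]{M}. We show (Theorem~\ref{thm:uu_mc})
that this implies both parts of Martin's conjecture for Borel functions. He
proved that many-one equivalence on $\cantor$ is not uniformly universal, and
left open the same question for recursive isomorphism. We answer it
(Theorem~\ref{thm:not_uu}): recursive isomorphism is not uniformly universal
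either. The obstruction is confined to a cone. Every countable Borel
equivalence relation has a Borel homomorphism to Turing equivalence such
that, after removing the preimage of any one cone, what remains reduces to
recursive isomorphism (Corollary~\ref{cor:off_cone}).

These reductions come from Theorem~\ref{thm:construction}. As in the proofs
for larger alphabets \cite{DK,ACH,M}, we code a point $y$ by listing the
values of Borel functions $g_0, g_1, \ldots$ along its orbit under a group
action. The danger is a computable map which assembles the code of an
unrelated point by taking the value of $g_n$ from $\gamma_n \cdot y$, with a
different group element $\gamma_n$ for each $n$. To defeat it, one makes two
functions $g_n$ and $g_m$ equal, and chooses them to take different values at
$\gamma_n \cdot y$ and $\gamma_m \cdot y$. This calls for a Borel coloring of
a graph of degree two. Three colors suffice, but we have only two symbols.

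The new idea is to let a real parameter choose which bit of a $3$-coloring to
use, and where. We arrange that any four parameters together run a complete
set of tests on a block of coordinates which a fifth leaves free for coding.
A forgery can then survive only finitely many parameters, and these are
computable from the colors along its orbit. So we need a parameter which
those colors do not compute. A counterexample to part I supplies one, but
only up to Turing equivalence. We therefore run the argument twice: first on
the parameter itself, and then on the point.

We do not determine which alternative of our dichotomy holds, and we do not
answer Slaman and Steel's question.

\subsection{Preliminaries}

We work in $\mathsf{ZFC}$. See \cite{MSS} for background on Martin's
conjecture and \cite{K} for descriptive set theory. Numbered references to
\cite{M} are to its arXiv version.

A function $F \from \cantor \to \cantor$ is \define{Turing invariant} if
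$x \equiv_T y$ implies $F(x) \equiv_T F(y)$. It is \define{uniformly
invariant} if indices witnessing $F(x) \equiv_T F(y)$ can be chosen as a
function of indices witnessing $x \equiv_T y$. It is \define{constant on a
cone} if its Turing degree is, and \define{above the identity} if
$F(x) \geq_T x$ on a cone. By Martin's cone theorem, a Turing invariant Borel
set which meets every cone contains a cone. We write $x^{(\alpha)}$ for the
$\alpha$th jump of $x$, where $\alpha < \omega_1$; its degree is well defined
on a cone.

We write $\equiv_m$ for many-one equivalence and $\equiv_1$ for recursive
isomorphism, always on $\cantor$. Thus $x \leq_m y$ if $x = y \circ \rho$ for
a computable $\rho$, and $x \equiv_1 y$ if $\rho$ can be taken to be a
permutation. The map sending a set to its cylinder is a Borel reduction from
$\equiv_m$ to $\equiv_1$. So if $\equiv_m$ is universal, then so is
$\equiv_1$.

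Let $\F_n$ be the free group on $n \leq \omega$ generators. We identify free
groups, and their products with $\omega$, with $\omega$ by computable
bijections under which the group operations are computable. By the
Feldman--Moore theorem, every countable Borel equivalence relation is
generated by a Borel action of $\F_\omega$. A countable group $\Delta$ acts
on $(\cantor)^\Delta$ by the left shift, and $\Free((\cantor)^\Delta)$ is the
set of points with trivial stabilizer. Our computable pairing function
satisfies $\langle k,e \rangle \geq k$.

\section{Counterexamples to part I of Martin's conjecture}

In this section we isolate the two properties of a counterexample that our
construction needs. We use the following known results.

\begin{thm}[Steel \cite{St}, Slaman--Steel \cite{SS}; see also
\cite{B,MSS}]\label{thm:ss}
Let $F$ be a Turing invariant Borel function.
\begin{enumerate}
\item If $F(x) \leq_T x$ on a cone, then $F$ is constant on a cone or
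$F(x) \equiv_T x$ on a cone.
\item If $F$ is uniformly invariant, then $F$ is constant on a cone or there
is $\alpha < \omega_1$ such that $F(x) \equiv_T x^{(\alpha)}$ on a cone.
\end{enumerate}
\end{thm}

\begin{thm}[Steifer {\cite[Lemma 3.1]{Stf}}]\label{thm:steifer}
The range of a countable-to-one Turing invariant Borel function meets every
cone.
\end{thm}

The next lemma is Lutz and Siskind's theorem on measure-preserving functions
\cite{LS}, which they prove under determinacy. We include a $\mathsf{ZFC}$
proof for Borel functions. Continuous uniformization on a comeager set is
also the basis of Yu's treatment in \cite{Y}.

\begin{lemma}[Lutz--Siskind]\label{lem:ls}
Let $F$ be a Turing invariant Borel function. Suppose that for every real
$t$, we have $F(x) \geq_T t$ on a cone. Then $F$ is above the identity.
\end{lemma}
\begin{proof}
By the cone theorem, the hypothesis is equivalent to the statement that for
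all $t$ and $b$ there is $x \geq_T b$ with $F(x) \geq_T t$. This is $\Pi^1_2$
in a code for $F$. Turing invariance is $\Pi^1_1$, and the conclusion is
$\Sigma^1_2$. By Shoenfield absoluteness we may therefore pass to a generic
extension satisfying $\mathsf{MA}_{\aleph_1}$, where all
$\boldsymbol{\Sigma}^1_2$ sets have the Baire property.

By $\boldsymbol{\Pi}^1_1$ uniformization, there is a function
$b \from \cantor \to \cantor$ with $\boldsymbol{\Pi}^1_1$ graph such that
$x \geq_T b(t)$ implies $F(x) \geq_T t$. This function is Baire measurable,
so it is continuous on the set $[T]$ of paths through some perfect tree $T$.
Choose $z \geq_T T$ so that $b(t) \leq_T t \oplus z$ for all $t \in [T]$.

Suppose $x \geq_T z \oplus b(z)$. Let $t \in [T]$ be the path which follows
the bits of $x$ at the successive splitting nodes of $T$. Then
$t \oplus z \equiv_T x$. So $x$ computes both $b(t)$ and $b(z)$, and hence
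$F(x) \geq_T t \oplus z \equiv_T x$.
\end{proof}

Combining the results of Steifer and Lutz--Siskind gives the following.

\begin{cor}\label{cor:ctbl}
A Turing invariant Borel function which is countable-to-one on a cone is
above the identity.
\end{cor}
\begin{proof}
For any $b$ in that cone, Theorem~\ref{thm:steifer} applies to
$x \mapsto F(x \oplus b)$. So for each $t$ the set
$\{x \colon F(x) \geq_T t\}$ meets every cone, and hence contains one. Apply
Lemma~\ref{lem:ls}.
\end{proof}

\begin{prop}\label{prop:counterexample}
Suppose $F$ is a Turing invariant Borel function which is neither constant on
a cone nor above the identity. Then:
\begin{enumerate}
\item $F(x) \nleq_T x$ on a cone.
\item For every Turing invariant Borel function $G$, there is a real $t$ such
that $t \nleq_T G(F(x))$ on a cone.
\end{enumerate}
\end{prop}
\begin{proof}
Part (1) follows from the cone theorem and Theorem~\ref{thm:ss}.(1). If (2)
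fails for $G$, then by the cone theorem $G \circ F$ satisfies the hypothesis
of Lemma~\ref{lem:ls}. So $x \leq_T G(F(x))$ on a cone. On this cone $F$ is
countable-to-one, contradicting Corollary~\ref{cor:ctbl}.
\end{proof}

Day and Marks formulate an analogue of Martin's conjecture for functions $f$
such that $x \equiv_T y$ implies $f(x) \equiv_m f(y)$
\cite[Conjecture 2.1]{DM}. Its first part says that if the many-one degree of
$f$ is not constant on a cone, then there is a real $c$ such that on a cone,
$x'$ or its complement is many-one reducible to $f(x)$ by a $c$-computable
function. They leave open whether their conjecture implies Martin's. For part
I and Borel functions, it does.

\begin{cor}\label{cor:m_version}
If part I of \cite[Conjecture 2.1]{DM} holds for Borel functions, then so
does part I of Martin's conjecture.
\end{cor}
\begin{proof}
Let $F$ be a Turing invariant Borel function which is not constant on a cone.
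Since $F(x) \equiv_T F(y)$ if and only if $F(x)' \equiv_m F(y)'$, the
hypothesis applies to $x \mapsto F(x)'$. So for some $c$ we have
$x \leq_T F(x)' \oplus c$ on a cone. Then $F$ is countable-to-one on this
cone, and Corollary~\ref{cor:ctbl} applies.
\end{proof}

\section{Uniform universality}

The following notion is due to Montalb\'an, Reimann and Slaman; see \cite{M}.

\begin{defn}
Let $(\varphi_i)_{i \in \omega}$ be partial Borel functions on a standard
Borel space, including the identity and closed under composition. They
\define{generate} the equivalence relation $E$ where $x \mathrel{E} y$
\define{via $(i,j)$} if $\varphi_i(x) = y$ and $\varphi_j(y) = x$. A
homomorphism $f$ between two relations $E$ and $E'$ presented in this way is
\define{uniform} if there is $u \from \omega^2 \to \omega^2$ such that
$x \mathrel{E} y$ via $(i,j)$ implies $f(x) \mathrel{E'} f(y)$ via $u(i,j)$.
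The relation $E'$ is \define{uniformly universal} with respect to its
generating family if every $E$ presented in this way has a uniform Borel
reduction to $E'$.
\end{defn}

The \define{uniform universality conjecture} \cite[Conjecture 1.4]{M} says
that a countable Borel equivalence relation is universal if and only if it is
uniformly universal with respect to every family that generates it.

\begin{thm}\label{thm:uu_mc}
Assume the uniform universality conjecture. Then for every Turing invariant
Borel function $F$, either $F$ is constant on a cone, or there is
$\xi < \omega_1$ such that $F(x) \equiv_T x^{(\xi)}$ on a cone. Hence both
parts of Martin's conjecture hold for Borel functions.
\end{thm}
\begin{proof}
Identify $\cantor$ with $2^{\F_2}$. The shift action of $\F_2$ is computable,
and its orbit equivalence relation $E_\infty$ is universal \cite{DJK}. For
$\gamma \in \F_2$ and each Turing functional $\Phi_i$, restrict the map
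$x \mapsto \gamma \cdot x$ to the Borel set
\[\{x \colon F(\gamma \cdot x) = \Phi_i(F(x))\}.\]
Since $F$ is Turing invariant, for each $\gamma$ these sets cover $\cantor$.
So the restricted maps, together with the identity and all compositions,
generate $E_\infty$. For each $\varphi$ in this family there are indices $d$
and $e$ such that $\varphi(x) = \Phi_d(x)$ and
$F(\varphi(x)) = \Phi_e(F(x))$ for all $x \in \dom(\varphi)$.

By the conjecture, there is a uniform Borel reduction $h$ from $\equiv_T$,
generated by the Turing functionals, to $E_\infty$ with this family. Then
both $h$ and $F \circ h$ are uniformly invariant. Being a reduction, $h$ is
countable-to-one, so it is not constant on a cone. By
Theorem~\ref{thm:ss}.(2), there is $\alpha$ such that
$h(x) \equiv_T x^{(\alpha)}$ on a cone.

Let $C$ be any cone on which this holds, and let $D$ be the set of $y$ such
that $y \equiv_T h(x)$ for some $x \in C$. Any such $x$ is computable from
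$y$, so $D$ is Borel. It is Turing invariant and meets every cone, so it
contains a cone. In particular, if $F \circ h$ is constant on a cone, then so
is $F$.

Otherwise, there is $\beta$ such that $F(h(x)) \equiv_T x^{(\beta)}$ on a
cone. If $\beta < \alpha$, then $F(y) <_T y$ on a cone, and $F$ is constant
on a cone by Theorem~\ref{thm:ss}.(1). If $\beta = \alpha + \xi$, then
$x^{(\beta)} \equiv_T (x^{(\alpha)})^{(\xi)}$ on a cone, and so
$F(y) \equiv_T y^{(\xi)}$ on a cone.
\end{proof}

We turn to recursive isomorphism, generated by the computable permutations.
The obstruction here is the following consequence of Marks's games.

\begin{lemma}[Marks]\label{lem:game}
Let $\Delta$ be freely generated by $(\delta_a)_{a \in \omega}$, and let
$h_a \from \Free((\cantor)^\Delta) \to 2$ be Borel for each $a$. Then there
is $x$ such that $h_a(\delta_a \cdot x) = h_a(x)$ for every $a$.
\end{lemma}
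\begin{proof}
By \cite[Theorem 1.2]{M}, whenever $\Free((\cantor)^\Delta)$ is partitioned
into Borel sets $(A_a)_{a \in \omega}$, there is some $a$ and a continuous
$\langle \delta_a \rangle$-equivariant injection from
$\Free((\cantor)^{\langle \delta_a \rangle})$ into $A_a$. If the lemma fails,
let $A_a$ be the set of $x$ for which $a$ is least with
$h_a(\delta_a \cdot x) \neq h_a(x)$. Composing the resulting injection with
$h_a$ gives a Borel $2$-coloring of the graph of the free part of the shift
action of $\Z$. No such coloring exists \cite{KST}.
\end{proof}

\begin{thm}\label{thm:not_uu}
Recursive isomorphism on $\cantor$ is not uniformly universal.
\end{thm}
\begin{proof}
Let $G = \F_2 * \langle \theta \rangle$, where $\theta$ has infinite order,
and let $E$ be the orbit equivalence relation of the subgroup $\F_2$ acting
on $(\cantor)^G$. Suppose $f$ is a uniform Borel homomorphism from $E$ to
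$\equiv_1$. We show that $f$ is not a reduction.

Uniformity assigns a computable permutation of $\omega$ to each of the two
generators of $\F_2$. This gives a computable action of $\F_2$ on $\omega$
such that
\[f(\gamma \cdot x)(a) = f(x)(\gamma^{-1} \cdot a)\]
for all $\gamma$, $x$ and $a$. Fix a computable sequence $s_0, s_1, \ldots$
which freely generates a subgroup $\Lambda \leq \F_2$.

By a back-and-forth construction, we build a computable permutation $\rho$ of
$\omega$ and elements $\gamma_a \in \Lambda$ such that
$\rho(a) = \gamma_a^{-1} \cdot a$. At each stage $\rho$ is a finite partial
injection, so its domain and range have the same number of points in each
$\Lambda$-orbit. Suppose we want to add $a$ to the domain. There is
$w \in \Lambda$ with $w^{-1} \cdot a \notin \ran(\rho)$, and we find one by
searching. Let $s$ be a generator $s_i$ which occurs neither in $w$ nor in
any element chosen at an earlier stage. The sequence
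$(s^{-k} w^{-1} \cdot a)_{k \geq 1}$ is either injective or returns to
$w^{-1} \cdot a$. So we can find $k \geq 1$ with
$s^{-k} w^{-1} \cdot a \notin \ran(\rho)$, and we set $\gamma_a = w s^k$.
Symmetrically, to add $b$ to the range, find $w$, a new generator $s$, and
$k \geq 1$ such that $a = s^k w \cdot b$ is not in $\dom(\rho)$, and set
$\gamma_a = s^k w$.

Let $\delta_a = \gamma_a \theta$. These elements freely generate a subgroup
$\Delta \leq G$. Indeed, consider the stage at which $\gamma_a$ is chosen,
and let $H$ be the subgroup generated by $\theta$ and all the $s_i$ other
than the new generator $s$. Then $H$ contains the elements $\delta_{a'}$ from
earlier stages, and $\delta_a \in H s^k H$. So
$\langle H, \delta_a \rangle = H * \langle s^k \rangle =
H * \langle \delta_a \rangle$.

For $z \in \Free((\cantor)^\Delta)$, define $\tilde{z} \in (\cantor)^G$ by
letting $\tilde{z}(g)$ be $0$ followed by $z(g)$ if $g \in \Delta$, and the
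constant sequence $1$ otherwise. The map $z \mapsto \tilde{z}$ is
$\Delta$-equivariant. An element of $G$ fixing $\tilde{z}$ must preserve
$\Delta$, so $\tilde{z}$ has trivial stabilizer in $G$. Apply
Lemma~\ref{lem:game} to the functions $h_a(z) = f(\tilde{z})(a)$. We obtain
$x \in (\cantor)^G$ with trivial stabilizer such that for every $a$,
\[f(x)(a) = f(\gamma_a \theta \cdot x)(a) = f(\theta \cdot x)(\rho(a)).\]
So $f(x) \equiv_1 f(\theta \cdot x)$, although $x$ and $\theta \cdot x$ are
not $E$-related.
\end{proof}

\section{Testing equality with two symbols}

For the rest of the paper, $\Gamma = \F_\omega$.

\begin{defn}
Suppose $\Gamma$ acts in a Borel way on a standard Borel space $Z$. For each
$\delta \in \Gamma$, the graph joining $z$ to $\delta \cdot z$ whenever they
are distinct has degree at most two, so it has a Borel $3$-coloring
\cite{KST}. Writing each color with two bits, we obtain Borel functions
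$\chi_{\delta,0}, \chi_{\delta,1} \from Z \to 2$ such that
\[\tag{$*$} \text{if $\chi_{\delta,e}(z) = \chi_{\delta,e}(\delta \cdot z)$
for both $e < 2$, then $\delta \cdot z = z$.}\]
A \define{color code} for the action is the Borel function
$c \from Z \to 2^{\Gamma \times 2 \times \Gamma}$ obtained from such a choice
of colorings by setting
$c(z)(\delta,e,\gamma) = \chi_{\delta,e}(\gamma \cdot z)$.
\end{defn}

Since $c(\eta \cdot z)(\delta,e,\gamma) = c(z)(\delta,e,\gamma\eta)$, the
Turing degree of $c(z)$ depends only on the orbit of $z$.

\begin{defn}
A \define{key} is a tuple $\kappa = (\tau_{r,e})_{r,e < 2}$ of four distinct
finite binary strings of the same length. A real $s$ \define{activates}
$\kappa$ if it extends one of these strings.
\end{defn}

In the next lemma, think of $h_n(x,s)$ as the $n$th bit of a codeword for
$x$, and of the sequence of bits $h_n(\gamma_n \cdot y,s)$ as an attempt to
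forge this codeword from the orbit of $y$. The conclusion is that a
successful forgery must use a single point throughout some block $A_\kappa$,
and that this block is not one of those used for testing.

\begin{lemma}\label{lem:test}
Suppose $\Gamma$ acts in a Borel way on $Z$, with color code $c$. Let
$S \subseteq \omega$ be infinite, let $(\gamma_n)_{n \in S}$ be elements of
$\Gamma$, and let $p$ be a real which computes $S$ and
$n \mapsto \gamma_n$. Then there are a $p$-computable partition of $S$ into
infinite sets $A_\kappa$ indexed by the keys, and Borel functions
$h_n \from Z \times \cantor \to 2$ for $n \in S$, with the following
property. Suppose $x,y \in Z$ and $s \in \cantor$ are such that
\begin{enumerate}
\item $s \nleq_T c(y) \oplus p$, and
\item $h_n(x,s) = h_n(\gamma_n \cdot y,s)$ whenever $n \in A_\kappa$ and $s$
activates $\kappa$.
\end{enumerate}
Then there is a key $\kappa$ which $s$ does not activate, such that
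$\gamma_n \cdot y$ is the same point for all $n \in A_\kappa$.
\end{lemma}
\begin{proof}
Take any $p$-computable partition of $S$ into infinite sets $A_\kappa$. Fix a
key $\kappa = (\tau_{r,e})_{r,e<2}$, list $A_\kappa$ as
$a_0 < a_1 < \cdots$, and let
$\delta_i = \gamma_{a_{i+1}} \gamma_{a_i}^{-1}$. If $s$ extends $\tau_{r,e}$,
then for each $i \equiv r \pmod 2$ define
\[h_{a_i}(z,s) = h_{a_{i+1}}(z,s) = \chi_{\delta_i,e}(z).\]
Set all values not defined in this way to $0$.

Say that $y$ \define{passes test $(r,e)$ at $\kappa$} if for all
$i \equiv r \pmod 2$,
\[\chi_{\delta_i,e}(\gamma_{a_i} \cdot y) =
\chi_{\delta_i,e}(\gamma_{a_{i+1}} \cdot y).\]
Since $\delta_i$ sends $\gamma_{a_i} \cdot y$ to
$\gamma_{a_{i+1}} \cdot y$, it follows from $(*)$ that if $y$ passes all four
tests at $\kappa$, then $\gamma_n \cdot y$ is the same for all
$n \in A_\kappa$.

Now suppose (1) and (2) hold. Let $P$ be the set of reals $s'$ such that for
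every key $\kappa = (\tau_{r,e})_{r,e<2}$ and all $r,e < 2$, if $s'$ extends
$\tau_{r,e}$, then $y$ passes test $(r,e)$ at $\kappa$. The failure of a test
is witnessed by two bits of $c(y)$. So $P$ is a $\Pi^0_1$ class relative to
$c(y) \oplus p$.

We have $s \in P$. For if $s$ extends the string $\tau_{r,e}$ of $\kappa$ and
$i \equiv r \pmod 2$, then (2) gives
\[\chi_{\delta_i,e}(\gamma_{a_i} \cdot y) = h_{a_i}(x,s) =
h_{a_{i+1}}(x,s) = \chi_{\delta_i,e}(\gamma_{a_{i+1}} \cdot y).\]
Every member of a finite $\Pi^0_1$ class is computable, and this relativizes.
So by (1), $P$ is infinite. Choose four distinct members
$(s_{r,e})_{r,e<2}$ of $P$ other than $s$, and choose $\ell$ so that these
five reals have distinct initial segments of length $\ell$. Let $\kappa$ be
the key $(s_{r,e} \restriction \ell)_{r,e<2}$. Then $s$ does not activate
$\kappa$. Since each $s_{r,e}$ is in $P$, the point $y$ passes all four tests
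at $\kappa$.
\end{proof}

\section{A nonuniform reduction}

Our main construction applies to pairs $(u,v)$ where the colors along the
orbit of $u$ do not compute $v$, and the colors along the orbit of $v$ do not
compute some fixed real $t$. The construction is itself equivariant. The
nonuniformity in Corollary~\ref{cor:main} comes from the map which sends $u$
to such a pair.

\begin{thm}\label{thm:construction}
There is a real $p$ with the following property. Suppose $\Gamma$ acts in a
Borel way on a standard Borel space $U$ and on $V = \cantor$, with color
codes $c_U$ and $c_V$. Let $t \in \cantor$, and let $Y \subseteq U \times V$
be a Borel set, invariant under the diagonal action, such that for all
$(u,v) \in Y$,
\begin{enumerate}
\item[(a)] $t \nleq_T c_V(v) \oplus p$, and
\item[(b)] $v \nleq_T c_U(u) \oplus p$.
\end{enumerate}
Then there is a Borel function $f \from Y \to 2^{\Gamma \times \omega}$ such
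that for all $x,y \in Y$:
\begin{enumerate}
\item $f(\delta \cdot y)(\gamma,n) = f(y)(\gamma\delta,n)$ for all
$\delta,\gamma \in \Gamma$ and $n \in \omega$. In particular,
$f(\delta \cdot y) \equiv_1 f(y)$.
\item If $f(x) \equiv_m f(y)$, then $x$ and $y$ are in the same orbit.
\end{enumerate}
\end{thm}
\begin{proof}
We will define Borel functions $g_n \from Y \to 2$ and set
\[f(y)(\gamma,n) = g_n(\gamma \cdot y).\]
This ensures (1). For each total computable
$\rho \from \Gamma \times \omega \to \Gamma \times \omega$, write
$\rho(1,n) = (\gamma^\rho_n, b^\rho_n)$. If $f(x) = f(y) \circ \rho$, then
\[\tag{$**$} g_n(x) = g_{b^\rho_n}(\gamma^\rho_n \cdot y)
\quad \text{for all $n$}.\]
Call $\rho$ \define{diagonal} if $b^\rho_n = n$ for infinitely many $n$,
\define{bounded} if $n \mapsto b^\rho_n$ has finite range, and
\define{scattered} if it is neither.

Choose pairwise disjoint sets $S_\rho \subseteq \omega$ as follows. If $\rho$
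is diagonal, $S_\rho$ is an infinite subset of $\{n \colon b^\rho_n = n\}$.
If $\rho$ is bounded, $S_\rho$ is any infinite set. If $\rho$ is scattered,
$S_\rho = \{n_\rho, m_\rho\}$, where $m_\rho = b^\rho_{n_\rho} \neq n_\rho$.
These sets can be built in $\omega$ stages, using finitely many new numbers
at each stage. For a scattered $\rho$ this is possible because
$b^\rho_n \neq n$ for almost all $n$, and $b^\rho_n$ lies outside any given
finite set for infinitely many $n$. Let $p$ be a real which computes every
$S_\rho$. It does not depend on the actions, on $t$, or on $Y$.

The heart of the proof is the treatment of diagonal $\rho$.

\begin{claim*}
Let $S \subseteq \omega$ be infinite, and suppose that $S$ and a family
$(\gamma_n)_{n \in S}$ in $\Gamma$ are computable from $p$. Then there are
Borel functions $g_n \from Y \to 2$ for $n \in S$ such that for all
$x,y \in Y$, if $g_n(x) = g_n(\gamma_n \cdot y)$ for every $n \in S$, then
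$x = \gamma_n \cdot y$ for some $n \in S$.
\end{claim*}
\begin{proof}\renewcommand{\qedsymbol}{$\square$ Claim.}
Apply Lemma~\ref{lem:test} to the action on $V$ and the family
$(\gamma_n)_{n \in S}$. This gives sets $A_\kappa$ and functions $h^V_n$.
Split each $A_\kappa$ into two infinite sets $B_\kappa$ and $C_\kappa$ by
taking alternate elements. For each $\kappa$, apply Lemma~\ref{lem:test}
again, to the action on $U$ and the family $(\gamma_n)_{n \in C_\kappa}$.
This gives a partition of $C_\kappa$ into sets $C_{\kappa,\lambda}$ indexed
by keys $\lambda$, and functions $h^U_n$ for $n \in C_\kappa$. Fix a Borel
injection $\iota \from U \to \cantor$.

Let $n \in A_\kappa$ and $(u,v) \in Y$. If $t$ activates $\kappa$, set
\[g_n(u,v) = h^V_n(v,t).\]
If $t$ does not activate $\kappa$, set
\[g_n(u,v) = \begin{cases}
v(i) & \text{if $n$ is the $i$th element of $B_\kappa$,}\\
h^U_n(u,v) & \text{if $n \in C_{\kappa,\lambda}$ and $v$ activates
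$\lambda$,}\\
\iota(u)(i) & \text{if $n$ is the $i$th element of $C_{\kappa,\lambda}$}\\
& \text{and $v$ does not activate $\lambda$.}
\end{cases}\]

Suppose $x = (u,v)$ and $y = (u^*,v^*)$ satisfy
$g_n(x) = g_n(\gamma_n \cdot y)$ for all $n \in S$. Then
$h^V_n(v,t) = h^V_n(\gamma_n \cdot v^*,t)$ whenever $n \in A_\kappa$ and $t$
activates $\kappa$. By (a), $t \nleq_T c_V(v^*) \oplus p$. So
Lemma~\ref{lem:test} with $s = t$ gives a key $\kappa$ which $t$ does not
activate, such that $\gamma_n \cdot v^*$ is the same real for all
$n \in A_\kappa$. The equations for $n \in B_\kappa$ say that this real
agrees with $v$ in every bit. Hence
\[\gamma_n \cdot y = (\gamma_n \cdot u^*, v)
\quad \text{for all $n \in A_\kappa$.}\]

These points are in $Y$, and
$c_U(\gamma_n \cdot u^*) \equiv_T c_U(u^*)$. So by (b),
$v \nleq_T c_U(u^*) \oplus p$. Moreover, for $n \in C_\kappa$ the points $x$
and $\gamma_n \cdot y$ have the same second coordinate, so the same clause of
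the definition of $g_n$ applies to both. Thus
$h^U_n(u,v) = h^U_n(\gamma_n \cdot u^*,v)$ whenever
$n \in C_{\kappa,\lambda}$ and $v$ activates $\lambda$. Now
Lemma~\ref{lem:test} with $s = v$ gives a key $\lambda$ which $v$ does not
activate, such that $\gamma_n \cdot u^*$ is the same point for all
$n \in C_{\kappa,\lambda}$. The equations for $n \in C_{\kappa,\lambda}$ say
that this point has the same image under $\iota$ as $u$. So
$x = \gamma_n \cdot y$ for every $n \in C_{\kappa,\lambda}$.
\end{proof}

We now define $g_n$ by recursion on $n$. Let $f_k(y)$ be the restriction of
$f(y)$ to $\Gamma \times \{0,\ldots,k-1\}$. It depends only on
$g_0, \ldots, g_{k-1}$.
\begin{itemize}
\item If $\rho$ is diagonal, then $(g_n)_{n \in S_\rho}$ are the functions
given by the Claim for the family $(\gamma^\rho_n)_{n \in S_\rho}$.
\item If $\rho$ is scattered, then $g_{n_\rho}$ is constantly $0$ and
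$g_{m_\rho}$ is constantly $1$.
\item If $\rho$ is bounded and $n$ is the $\langle k,e \rangle$th element of
$S_\rho$, then $g_n(y) = 1$ if and only if $e \in (f_k(y) \oplus p)'$. This
is a legitimate recursion, since $k \leq \langle k,e \rangle \leq n$.
\item If $n$ is in no $S_\rho$, then $g_n$ is constantly $0$.
\end{itemize}
By induction each $g_n$ is Borel, and hence so is $f$.

To prove (2), suppose $f(x) = f(y) \circ \rho$ and
$f(y) = f(x) \circ \sigma$, where $\rho$ and $\sigma$ are computable. By
$(**)$ at $n_\rho$, the function $\rho$ is not scattered, and likewise for
$\sigma$. If $\rho$ is diagonal, then $(**)$ gives
$g_n(x) = g_n(\gamma^\rho_n \cdot y)$ for all $n \in S_\rho$, and the Claim
shows that $x$ and $y$ are in the same orbit. The same holds if $\sigma$ is
diagonal.

The remaining possibility is that both are bounded. Choose $k$ greater than
all $b^\rho_n$ and all $b^\sigma_n$. By $(**)$, the real $f_k(y)$ computes
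the sequence $(g_n(x))_{n \in \omega}$. Reading this sequence along $S_\rho$,
we find that
\[(f_k(x) \oplus p)' \leq_T f_k(y) \oplus p.\]
Symmetrically, $(f_k(y) \oplus p)' \leq_T f_k(x) \oplus p$. So
$f_k(x) \oplus p$ computes its own jump, which is impossible.
\end{proof}

We can now prove the dichotomy.

\begin{cor}\label{cor:main}
At least one of the following holds.
\begin{enumerate}
\item Every Turing invariant Borel function is either constant on a cone or
above the identity.
\item Recursive isomorphism and many-one equivalence on $\cantor$ are both
universal countable Borel equivalence relations.
\end{enumerate}
\end{cor}
\begin{proof}
Let $F$ be a counterexample to (1), and let $E$ be a countable Borel
equivalence relation on a standard Borel space $U$. We reduce $E$ to both
$\equiv_1$ and $\equiv_m$.

Split the generators of $\Gamma$ into two infinite sets. Let the first set
act on $U$ so as to generate $E$, and trivially on $V = \cantor$. Let the
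second act on $V$ so as to generate $\equiv_T$, and trivially on $U$. Then
the diagonal action generates $E \times {\equiv_T}$. Fix color codes $c_U$
and $c_V$, and let $p$ be as in Theorem~\ref{thm:construction}.

The function $G(v) = c_V(v) \oplus p$ is Borel and Turing invariant. By
Proposition~\ref{prop:counterexample}, there are reals $t$ and $b \geq_T p$
such that for all $z \geq_T b$,
\[F(z) \nleq_T z \quad \text{and} \quad t \nleq_T c_V(F(z)) \oplus p.\]
Define $H(u) = F(c_U(u) \oplus b)$. This is a Borel homomorphism from $E$ to
$\equiv_T$. So
\[Y = \{(u,v) \colon v \equiv_T H(u)\}\]
is an invariant Borel set, and $u \mapsto (u,H(u))$ is a Borel reduction from
$E$ to the orbit equivalence relation on $Y$.

Let $(u,v) \in Y$ and $z = c_U(u) \oplus b$, so that $v \equiv_T F(z)$. Then
$c_V(v) \equiv_T c_V(F(z))$, which gives (a) of
Theorem~\ref{thm:construction}. Also $v \nleq_T z$ and
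$c_U(u) \oplus p \leq_T z$, which gives (b). Let $f$ be the function given by
the theorem. Then $u \mapsto f(u,H(u))$ sends $E$-related points to
recursively isomorphic reals, and unrelated points to reals which are not
many-one equivalent.
\end{proof}

Steifer's theorem enters this proof only through Corollary~\ref{cor:ctbl}.
Without it, the same argument proves the dichotomy with ``above the
identity'' replaced by ``countable-to-one on a cone''.

The construction also has an unconditional consequence.

\begin{cor}\label{cor:off_cone}
Let $E$ be a countable Borel equivalence relation on $U$. There is a Borel
homomorphism $c$ from $E$ to $\equiv_T$ such that for every real $t$, the
restriction of $E$ to $U_t = \{u \colon t \nleq_T c(u)\}$ is Borel reducible
to both $\equiv_1$ and $\equiv_m$.
\end{cor}
\begin{proof}
Fix a Borel action of $\Gamma$ generating $E$, and let
$c(u) = c_U(u) \oplus p$. Let $\Gamma$ act trivially on $V$, and take all the
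colorings of $V$ to be constantly $0$, so that each $c_V(v)$ is computable.
If $U_t$ is nonempty, then $t \nleq_T p$. So $Y = U_t \times \{t\}$ satisfies
(a) and (b) of Theorem~\ref{thm:construction}.
\end{proof}

These reductions are uniform with respect to the chosen action of $\Gamma$.
So by the proof of Theorem~\ref{thm:not_uu}, the cone cannot in general be
dropped from this construction. Each $u$ belongs to $U_t$ for all but
countably many $t$. By Fubini's theorem, for any Borel probability measure on
$U$ some $U_t$ is conull. Thus Corollary~\ref{cor:off_cone} contains Marks's
theorem that recursive isomorphism is measure universal
\cite[Theorem 1.8]{M}.

\section{Open questions}

We do not know whether the two alternatives in Corollary~\ref{cor:main}
exclude each other.

\begin{question}
If many-one equivalence on $\cantor$ is universal, must Martin's conjecture
fail for some Borel function?
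\end{question}

Together with \cite[Corollary 5.6]{DM}, a positive answer would show that
Martin's conjecture settles Slaman and Steel's question negatively.

Our construction depends on a parameter whose orbit avoids a cone. A function
above the identity does not provide one, so the argument says nothing about
part II.

\begin{question}
If recursive isomorphism on $\cantor$ is not universal, does part II of
Martin's conjecture hold for Borel functions?
\end{question}

There are now two hypotheses known to make recursive isomorphism universal,
and it is natural to compare them.

\begin{question}
If part I of Martin's conjecture fails for a Borel function, is Turing
equivalence hyper-recursively-finite?
\end{question}

The diagram below collects the implications discussed in this paper. All
versions of Martin's conjecture in it are restricted to Borel functions.

\begin{center}
\begin{tikzpicture}[scale=.9, every node/.style={font=\footnotesize,
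align=center}]
\node (uu) at (-0.5,3.2) {Uniform universality conjecture};
\node (ri) at (-3.8,1.6) {$\equiv_1$ is not universal};
\node (m) at (-3.8,0) {$\equiv_m$ is not universal};
\node (mc) at (1.5,1.6) {Martin's conjecture};
\node (ss) at (-3.8,-1.8) {$\equiv_T$ is not\\ hyper-recursively-finite};
\node (p1) at (1.5,-1.8) {Part I of\\ Martin's conjecture};
\node (tm) at (5,0) {Part I of\\ \cite[Conjecture 2.1]{DM}};
\draw[->] (uu) -- node[above left] {\ref{thm:not_uu}} (ri);
\draw[->] (uu) -- node[above right] {\ref{thm:uu_mc}} (mc);
\draw[->] (ri) -- (m);
\draw[->] (m) -- node[left] {\cite{DM}} (ss);
\draw[->] (m) -- node[above right] {\ref{cor:main}} (p1);
\draw[->] (mc) -- (p1);
\draw[->] (tm) -- node[below right] {\ref{cor:m_version}} (p1);
\end{tikzpicture}
\end{center}

\end{document}
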